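\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ul}{\underline}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\sG}{\mathsf G}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\var}{Var}

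\title{Bulk eigenvalue fluctuations of Erd\H{o}s--R\'enyi graphs:\\
the centre of the spectrum and the sparsity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study individual eigenvalues of the Erd\H{o}s--R\'enyi graph $\mathcal G(N,p)$, $p\le 1/2$. When $Np/\log N\to\infty$ we prove a joint central limit theorem for all bulk eigenvalues, including those at the centre of the spectrum. The covariance is the sum of a rank-one part caused by sparsity and the logarithmic part of the GOE. At a bulk energy $E\neq0$ we find the sharp threshold for the central limit theorem: it is $|E|Np=\sqrt{(\log N)/2}$. For all but $o(N)$ eigenvalues the theorem holds as soon as $Np\to\infty$.
\end{abstract}

\section{Introduction and statements of results}

Let $\cA$ be the adjacency matrix of $\mathcal G(N,p)$ with $p\le1/2$, so that the entries above the diagonal are independent Bernoulli variables with mean $p$. The diagonal may be zero or, as in \cite{He}, consist of further independent Bernoulli variables with mean $p$. We allow both conventions. Set
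\[
d:=Np,\qquad q:=\sqrt{Np(1-p)},\qquad A:=\cA/q ,
\]
and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $A$. The semicircle density and its quantiles are given by $\varrho(x):=\frac1{2\pi}\sqrt{(4-x^2)_+}$ and $N\int_{-2}^{\gamma_i}\varrho=i-1/2$.

A bulk eigenvalue of a Wigner matrix is asymptotically Gaussian on the scale $\sqrt{\log N}/N$. This was shown in \cite{Gu} for the GUE, in \cite{OR} for the GOE, and in \cite{BM,LaS} in general. Sparse matrices behave differently. For $N^\varepsilon\le d\le N^{1-\varepsilon}$ and $|\gamma_i|\ge N^{-c}$, He \cite{He} proved that a bulk eigenvalue $\lambda_i$ is asymptotically Gaussian with the much larger variance $\gamma_i^2/(2N^2p)$. All these eigenvalues are driven by one random variable, essentially the number of edges, which Huang, Landon and Yau \cite{HLY} had found at the spectral edge. He and Knowles \cite{HK21} extended this to all nontrivial eigenvalues away from $0$ for $N^\varepsilon\le d\le N^{1/3-\varepsilon}$, and described the fluctuations as a superposition of a sparse component and a GOE component.

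Two questions remain. First, near the centre of the spectrum these works give only an upper bound on the fluctuations. Second, they need $d\ge N^\varepsilon$. For smaller $d$ one has a central limit theorem (CLT) for smooth linear statistics \cite{ST}, local laws \cite{EKYY,HKM,ADK}, and bulk universality for $d\ge(\log N)^{2+\varepsilon}$ \cite{HeK}. To our knowledge no limit law for an individual bulk eigenvalue was known there.

We address both questions. Define
\begin{equation}\label{V}
V_{ij}:=\frac{\gamma_i\gamma_j}{2N^2p}+\frac{1}{\pi^2N^2\varrho(\gamma_i)\varrho(\gamma_j)}\log\frac{N}{1+|i-j|},
\qquad X_i:=\frac{\lambda_i-\E\lambda_i}{\sqrt{V_{ii}}} .
\end{equation}

\begin{theorem}[Main result]\label{main}
Fix $\tau\in(0,1/2)$ and $k\in\mathbb N$, and let $i_1,\dots,i_k\in[\tau N,(1-\tau)N]$. Assume one of the following.
\begin{itemize}
\item[(a)] $Np/\log N\to\infty$.
\item[(b)] $|\gamma_{i_\alpha}|\ge\tau$ and $|\gamma_{i_\alpha}|\,Np\ge(1+\tau)\sqrt{(\log N)/2}$ for every $\alpha$.
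\end{itemize}
If $V_{i_\alpha i_\beta}(V_{i_\alpha i_\alpha}V_{i_\beta i_\beta})^{-1/2}\to\mathcal J_{\alpha\beta}$ for all $\alpha,\beta$, then
\[
(X_{i_1},\dots,X_{i_k})\overset{d}{\longrightarrow}\cN_k(0,\mathcal J).
\]
\end{theorem}

In the range of \cite{He} the first term of \eqref{V} dominates, and we recover the correlations $\pm1$ found there. The second term takes over when $|i-N/2|$ is below $N\sqrt{p\log N}$. In particular, under (a) the median eigenvalue behaves like that of the GOE:
\[
\frac N{\sqrt{\log N}}\big(\lambda_{\lceil N/2\rceil}-\E\lambda_{\lceil N/2\rceil}\big)\overset{d}{\longrightarrow}\cN(0,1).
\]
The next theorem shows that the constant in (b) is sharp, and that $\log N$ in (a) cannot be replaced by anything of smaller order.

\begin{theorem}\label{sharp}
Fix $\tau\in(0,1/2)$ and $E\in(-2,2)$, and let $Np\to\infty$. Suppose that $E\ne0$ and $|E|Np\le(1-\tau)\sqrt{(\log N)/2}$, or that $E=0$ and $Np\le(\frac12-\tau)\log N$. Then there are deterministic $i=i_N$ and $x_N$ such that $\gamma_i\to E$ and $\P(\lambda_i=x_N)\to1$.
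\end{theorem}

Such an eigenvalue has no nondegenerate limit law under any normalization. However, these eigenvalues are rare.

\begin{theorem}\label{most}
Fix $\tau\in(0,1/2)$ and let $Np\to\infty$. There is a deterministic set $\mathcal E$ of $o(N)$ indices such that Theorem \ref{main} holds with (a), (b) replaced by the condition that $|\gamma_{i_\alpha}|\ge\tau$ and $i_\alpha\notin\mathcal E$ for every $\alpha$.
\end{theorem}

We also obtain the CLT for the counting function $\Sigma(E):=|\{i:\lambda_i\le E\}|$ at every bulk energy. Put
\begin{equation}\label{sigma}
\sigma(E,E'):=\frac{EE'\varrho(E)\varrho(E')}{2p}+\frac1{\pi^2}\log\frac1{|E-E'|+N^{-1}},\qquad \sigma(E):=\sigma(E,E)^{1/2}.
\end{equation}

\begin{theorem}\label{count}
Fix $\tau>0$. If $Np/\log N\to\infty$ and $|E|\le2-\tau$, then $(\Sigma(E)-\E\Sigma(E))/\sigma(E)\overset{d}{\longrightarrow}\cN(0,1)$.
\end{theorem}

We do not treat the more general entry distributions of \cite{He}. Apart from Theorems \ref{sharp} and \ref{most}, we also make no claim when $\gamma_i\to0$ and $Np=O(\log N)$, or in the critical window of (b).

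Let us describe the proofs. Away from $0$, the Efron--Stein inequality shows that a smoothed counting function is, to leading order, an affine function of the number of edges. To pass to a single eigenvalue one must exclude atoms of more than $\sqrt{N/d}$ eigenvalues. The largest atom near $E$ has about $Ne^{-E^2d^2}$ eigenvalues, already produced by isolated stars, and this gives the threshold. That small trees disrupt the bulk at $d\asymp\sqrt{\log N}$ was observed by Alt, Ducatez and Knowles \cite{ADK} in their study of eigenvectors.

At the centre, the sparse fluctuations must be shown to cancel to all orders in $1/d$. We use a closed system of loop equations for the averages of the powers $G_{ii}^k$ of the Green function entries, and show that it nearly respects the symmetry $E\mapsto-E$. The use of loop equations and recursive moment bounds goes back, in this context, to \cite{HK17,LeS,He}.

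Both parts need a local law outside the range of the known ones. We prove it by the usual bootstrap in the spectral scale \cite{EKYY}, with a Fourier small-ball estimate and Chatterjee's exchangeable-pair method \cite{Ch} in place of large deviation bounds. For very small $d$ it is similar in spirit to the analysis of Galton--Watson trees in \cite{AB}.

Section \ref{s2} collects tools and states the local law. Section \ref{s3} derives the theorems from Propositions \ref{clt} and \ref{weg}, which are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} proves the local law.

\subsection*{Conventions}
Everything not called fixed or constant may depend on $N$, which is taken large. We write $L:=\log N$. The letters $c,C$ denote positive constants, $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. We set $\langle X\rangle:=X-\E X$ and $\ul B:=N^{-1}\tr B$, and write $\av_i$, $\av_{ij}$ for averages over all values of the indices.

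\section{Preliminaries}\label{s2}

Passing to subsequences, we may assume that we are in the supercritical or in the very sparse regime:
\[
\text{(S)}\quad d/L\to\infty,\qquad\qquad\text{(V)}\quad d\to\infty\ \text{ and }\ d\le L^2 .
\]
Let $H:=A-\E A$, and let $J$ be the matrix of ones. If the diagonal of $\cA$ is zero, we add the constant $p/q$ to all eigenvalues, which affects none of the theorems. Then $A=H+(p/q)J$ under both conventions, so $\Sigma$ differs by at most $1$ from the counting function $\Sigma_H$ of $H$.

Fix a small $\kappa>0$ and let $I:=[-2+\kappa,2-\kappa]$. We write $z=E+\ii\eta$ and $\chi:=(N\eta)^{-1/2}$. All estimates are uniform in $E\in I$. As $\kappa$ is arbitrary, we also use them on slightly larger intervals. For $0<\eta\le1$, the Stieltjes transform $m=m(z)$ of $\varrho$ satisfies
\[
1+zm+m^2=0,\quad |m|\le1,\quad \im m\asymp|z+2m|\asymp1,\quad |m'|\lesssim1,\quad m=-\tfrac E2+\ii\pi\varrho(E)+O(\eta).
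\]
Since $1+zs+s^2=(s-m)(s-1/m)$, we have
\begin{equation}\label{stab}
|s-m|\lesssim|1+zs+s^2|\qquad\text{whenever }\im s\ge0 .
\end{equation}

\subsection{Green functions}
Let $G:=(H-z)^{-1}$. Let $G^{(T)}$ be the Green function with the rows and columns in $T$ removed, padded with zeros. We use the Ward identity $\sum_j|G_{ij}|^2=\im G_{ii}/\eta$ and the Schur formulas
\begin{equation}\label{schur}
\frac1{G_{ii}}=H_{ii}-z-\sum_{j,k}H_{ij}G^{(i)}_{jk}H_{ki},\qquad G_{jk}-G^{(i)}_{jk}=\frac{G_{ji}G_{ik}}{G_{ii}} .
\end{equation}
They give
\begin{equation}\label{minor}
\sum_j|G_{jj}-G^{(i)}_{jj}|\le1/\eta .
\end{equation}
By the Sherman--Morrison formula, the same bound holds with $G^{(i)}$ replaced by the Green function of a symmetric rank-one perturbation of $H$. From $|\partial_\eta G_{jj}|\le\im G_{jj}/\eta$ we get, for $u\ge1$,
\begin{equation}\label{mono}
|G_{jj}(E+\ii\eta)|\le u|G_{jj}(E+\ii u\eta)|,\qquad \im G_{jj}(E+\ii\eta)\ge u^{-1}\im G_{jj}(E+\ii u\eta).
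\end{equation}
If $h\in\mathbb R^N$ consists of independent copies of $H_{12}$ and $B=B^{\mathsf T}$ is deterministic, then
\begin{equation}\label{quad}
\E|h^*Bh-\ul B|^2\le\frac1{Nq^2}\sum_j|B_{jj}|^2+\frac2{N^2}\sum_{j,k}|B_{jk}|^2 .
\end{equation}

The following local law is proved in Section \ref{s6}. Set
\[
\omega:=\min\{q^2,N\eta\},\qquad \cD:=\av_j\big(|G_{jj}-m|\wedge1\big).
\]

\begin{proposition}\label{ll}
There are constants $K,C,c>0$ with the following properties.

(i) In regime (S), for $L^{1/4}/N\le\eta\le1$, $u\ge1$ and $0<t\le1$,
\[
\P\big(|G_{11}|\vee|G^{(2)}_{11}|>Ku\big)\le Ce^{-c\min\{d,uN\eta\}},\qquad \P(\cD>t)\le Ce^{-ct^2\omega}.
\]

(ii) In regime (V), for $N^{-2/3}\le\eta\le1$, with probability at least $1-e^{-N^c}$,
\[
\cD\le Cd^{-1/2}\qquad\text{and}\qquad \av_j\ind(|G_{jj}|>K)\le C\delta_N,\quad\text{where }\delta_N:=e^{-cd}+N^{-1/7}.
\]
\end{proposition}

In both cases $G_{11}-m\to0$ in probability, by the symmetry among the vertices. In case (i), integrating the tails (note that $|G_{11}|\le N$) gives
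\begin{equation}\label{L2}
\|\ul G-m\|_2\lesssim\chi+q^{-1}.
\end{equation}

\subsection{The smoothed counting function}
Define
\[
F(z):=\int\Sigma_H(E-x)\,\frac{\eta\dd x}{\pi(x^2+\eta^2)}=-\frac1\pi\im\tr\log(H-z).
\]
Then $\partial_EF=\frac N\pi\im\ul G$ and $\partial_\eta F=\frac N\pi\re\ul G$. Summing $\arctan\frac\eta x=\frac{\eta x}{x^2+\eta^2}+O\big(\frac{\eta^2}{x^2+\eta^2}\big)$ over the eigenvalues yields
\begin{equation}\label{unsmooth}
|\Sigma_H(E)-F(z)|\lesssim N\eta\,|\ul G(z)| .
\end{equation}

Given $i,j$ and a function $\Psi$ of the graph, let $\Psi'$ be its value after $\cA_{ij}=\cA_{ji}$ is replaced by $1-\cA_{ij}$. This changes $H_{ij}$ by $\theta=\theta_{ij}:=(1-2\cA_{ij})/q$. Put $\partial_{ij}\Psi:=(\Psi'-\Psi)/\theta$, and $\partial_{ii}\Psi:=0$ if the diagonal of $\cA$ is zero. Then $\partial_{ij}\Psi$ does not depend on $\cA_{ij}$, and
\begin{equation}\label{ibp}
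\E H_{ij}\Psi=\frac1N\E\,\partial_{ij}\Psi,\qquad \partial_{ij}(\Psi\phi)=\phi\,\partial_{ij}\Psi+\Psi'\partial_{ij}\phi,\qquad \var\Psi\le\frac1N\sum_{i\le j}\E|\partial_{ij}\Psi|^2 .
\end{equation}
The last bound is the Efron--Stein inequality. For $i\ne j$, the resolvent identity on the block $\{i,j\}$ gives
\begin{equation}\label{flip}
G'_{ii}=\frac{G_{ii}}{D},\quad G'_{ij}=\frac{G_{ij}+\theta G_{ij}^2-\theta G_{ii}G_{jj}}{D},\quad D:=(1+\theta G_{ij})^2-\theta^2G_{ii}G_{jj},
\end{equation}
and $D=\det(H'-z)/\det(H-z)$. If $G_{ii},G_{jj},G_{ij}$ are $O(1)$, then $F'-F=-\frac1\pi\im\log D$ with the principal branch, by continuity in $\theta$. Hence
\begin{equation}\label{dF}
\partial_{ij}F=-\frac2\pi\im G_{ij}+\frac\theta\pi\im(G_{ii}G_{jj})+O\Big(\frac{|G_{ij}|}q+\frac{|\im(G_{ii}G_{jj})|}{q^3}\Big).
\end{equation}
Similarly $\partial_{ii}F=O(1)$ if $G_{ii}=O(1)$. By interlacing, $|\partial_{ij}F|\le q$ always.

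Let $Z:=q^{-2}\sum_{i<j}(\cA_{ij}-p)$. It is asymptotically Gaussian, with variance $(2p)^{-1}+O(1)$.

\begin{lemma}\label{es}
Fix $\Gamma>0$ and let $\mathcal O$ be the event $|G_{11}|,|G_{22}|,|G_{12}|\le\Gamma$. For $\eta\le1$,
\[
\var\big(F(z)+E\varrho(E)Z\big)\lesssim\frac1\eta+\frac N{q^2}\E\ind_{\mathcal O}\big|\im(G_{11}G_{22})+\pi E\varrho(E)\big|^2+\frac{NE^2}{q^6}+Nq^2\P(\mathcal O^c).
\]
\end{lemma}

\begin{proof}
Apply the Efron--Stein inequality. As $\partial_{12}F$ does not depend on $\cA_{12}$, we may restrict its expectation to $\{\cA_{12}=0\}$, where $\theta=1/q$, at the cost of a factor $2$. Now use \eqref{dF}, $\partial_{12}Z=1/q$, and $\E\ind_{\mathcal O}|G_{12}|^2\lesssim\chi^2$, which follows from the Ward identity and symmetry. The diagonal entries contribute $O(1+q^2\P(\mathcal O^c))$.
\end{proof}

\section{Proof of main results}\label{s3}

We assume the following two propositions for now.

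\begin{proposition}\label{clt}
In regime (S), let $\tS(E):=F(E+\ii L^{1/4}/N)$. Then $\E\tS(0)=N/2+O(\sqrt N)$. Moreover, for fixed $k$, energies $E,E_1,\dots,E_k\in I$ and real $s_\alpha=O(1/\sigma(E_\alpha))$,
\begin{equation}\label{gauss}
\begin{gathered}
\|\langle\tS(E)\rangle\|_2\lesssim\sigma(E),\\
\E\exp\Big(\ii\sum_\alpha s_\alpha\langle\tS(E_\alpha)\rangle\Big)=\exp\Big(-\frac12\sum_{\alpha,\beta}s_\alpha s_\beta\,\sigma(E_\alpha,E_\beta)\Big)+o(1).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proposition}\label{weg}
In regime (V), let $E\in I$ satisfy $|E|\ge\tau/2$ and $E^2d^2\ge(1+\tau)L/2$, and let $\eta\asymp(Nd)^{-1/2}$. Then $\E\im\ul G(z)=\pi\varrho(E)+o(1)$.
\end{proposition}

\subsection{Approximating the counting function}
We define $\tS$ in regime (V) as well. Let $\mathcal K$ be the probability density proportional to $\prod_{j=1}^{11}(x^2+j^2)^{-1}$. By partial fractions, $\mathcal K(x)=\sum_jb_j\frac{j}{\pi(x^2+j^2)}$ with constants $b_j$ that sum to $1$. With $\eta_0:=N^{-3/5}$, put
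\[
\tS(E):=\int\Sigma_H(E-\eta_0x)\mathcal K(x)\dd x=\sum_jb_jF(E+\ii j\eta_0).
\]
In both regimes let $\Sigma_0:=\E\tS$, and define $\hg_i$ by $\Sigma_0(\hg_i)=i$. Let $\delta:=0$ in (S) and $\delta:=N^{-11/20}$ in (V). From now on $i\in[\tau N,(1-\tau)N]$, with $|\gamma_i|\ge\tau$ in regime (V). We take $\kappa$ so small that $|\gamma_i|\le2-2\kappa$ for all such $i$.

\begin{lemma}\label{prop}
The following hold for $E\in I$.
\begin{itemize}
\item[(i)] $\tS(E-\delta)-r_E\le\Sigma(E)\le\tS(E+\delta)+r_E$, where $\|r_E\|_2\lesssim L^{1/4}$.
\item[(ii)] The estimates \eqref{gauss} hold; in regime (V) we require $|E|,|E_\alpha|\ge\tau/2$.
\item[(iii)] $\Sigma_0'(E)\ge(1-o(1))N\varrho(E)$. In regime (S), $\Sigma_0'(E)=(1+o(1))N\varrho(E)$.
\item[(iv)] $\hg_i=(1+o(1))\gamma_i+O(N^{-1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
In regime (S), (i) and (iii) follow from \eqref{L2} and \eqref{unsmooth}, and (ii) is part of Proposition \ref{clt}. Integrating (iii) from $0$ and using $\Sigma_0(0)=N/2+O(\sqrt N)$ gives (iv).

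In regime (V), the mass of $\mathcal K$ outside $[-\delta/\eta_0,\delta/\eta_0]$ is $O(N^{-21/20})$, so (i) holds with $r_E=2$. For (ii), apply Lemma \ref{es} with $\Gamma=K$ at $\eta=j\eta_0$. Proposition \ref{ll}(ii) and the Ward identity give $\P(\mathcal O^c)\lesssim\delta_N+\chi^2=o(d^{-2})$. Also $\im(G_{11}G_{22})+\pi E\varrho(E)\to0$ in probability. Hence
\[
\|\langle\tS(E)\rangle+E\varrho(E)Z\|_2=o(\sqrt{N/d}).
\]
This implies (ii), since $\sigma(E)^2\asymp N/d$ for $|E|\ge\tau/2$. Next, $\Sigma_0'(E)/N$ is the expectation of $\frac1\pi\sum_jb_j\im G_{11}(E+\ii j\eta_0)$. This variable is nonnegative because $\mathcal K\ge0$, and it equals $\varrho(E)+o(1)$ in probability. This proves (iii). Finally, (iv) follows from the semicircle law, which holds whenever $d\to\infty$ (see e.g.\ \cite{TVW}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Combine parts (i) and (ii) of Lemma \ref{prop}, noting that $\sigma(E)\gtrsim\sqrt L$.
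\end{proof}

\subsection{From the counting function to the eigenvalues}
Put $\sigma_i:=\sigma(\gamma_i)$ and $\ell_i:=\sigma_i/(N\varrho(\gamma_i))=\sqrt{V_{ii}}$. We call a sequence of indices $i=i_N$ \emph{regular} if
\begin{equation}\label{reg}
\Sigma_0(\hg_i+x\ell_i)=i+(x+o(1))\sigma_i\qquad\text{for every fixed }x\in\mathbb R .
\end{equation}

\begin{lemma}\label{transfer}
The conclusion of Theorem \ref{main} holds if $i_1,\dots,i_k$ are regular.
\end{lemma}

\begin{proof}
Fix $x_1,\dots,x_k$ and let $E_\alpha:=\hg_{i_\alpha}+x_\alpha\ell_{i_\alpha}$. Then $\lambda_{i_\alpha}\le E_\alpha$ if and only if $\Sigma(E_\alpha)\ge i_\alpha$. We have $\delta=o(\ell_{i_\alpha})$ and $\Sigma_0$ is increasing. So by Lemma \ref{prop}(i) and \eqref{reg}, this event lies between two events of the form
\[
-\langle\tS(E_\alpha\mp\delta)\rangle/\sigma_{i_\alpha}\le x_\alpha+o(1),
\]
where $o(1)$ tends to zero in probability.

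We identify the covariance. By Lemma \ref{prop}(iv), replacing $\gamma_{i_\alpha}$ by $E_\alpha\mp\delta$ changes $E\varrho(E)/\sqrt p$ by $o(\sigma_{i_\alpha})$. The logarithmic terms in \eqref{V} and \eqref{sigma} are negligible in the correlations unless $\sigma_{i_\alpha},\sigma_{i_\beta}\le L$. In that case we are in regime (S), where $|\hg_i-\hg_j|\asymp|i-j|/N$, and therefore
\[
\log(|E_\alpha-E_\beta|+N^{-1})=\log\frac{1+|i_\alpha-i_\beta|}N+O(\log L).
\]
Thus \eqref{gauss} shows that $((\lambda_{i_\alpha}-\hg_{i_\alpha})/\ell_{i_\alpha})_\alpha$ converges to $\cN_k(0,\mathcal J)$.

It remains to replace $\hg_i$ by $\E\lambda_i$, for which we prove uniform integrability. Let $1\le x\le c/\ell_i$ with $c$ small, and $E=\hg_i\pm x\ell_i$. Then $|\Sigma_0(E\mp\delta)-i|\gtrsim x\sigma_i$ by Lemma \ref{prop}(iii), and $\sigma(E\mp\delta)\lesssim\sigma_i+x\ell_i/\sqrt p$. Chebyshev's inequality gives
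\[
\P(|\lambda_i-\hg_i|>x\ell_i)\lesssim x^{-2}+(N^2p)^{-1}.
\]
The integral of the last term over $x\le c/\ell_i$ is $O(1/d)$. Finally, resampling the edges at one vertex changes $\Sigma(E)$ by at most $1$, by interlacing. So Azuma's inequality gives $\P(|\lambda_i-\hg_i|>c)\le e^{-c'N}$, while $|\lambda_i|\le N$ always.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In regime (S) every index is regular by Lemma \ref{prop}(iii). It remains to consider (b) in regime (V). There $\ell_i\asymp(Nd)^{-1/2}$, and $E=\hg_i$ satisfies the assumptions of Proposition \ref{weg}. The semigroup property of the Cauchy kernel gives
\[
\int\frac{\Sigma_0'(\hg_i+u\ell_i)}{N}\frac{\dd u}{1+u^2}=\sum_jb_j\,\E\im\ul G\big(\hg_i+\ii(\ell_i+j\eta_0)\big)=\pi\varrho(\gamma_i)+o(1).
\]
The function $u\mapsto\Sigma_0'(\hg_i+u\ell_i)/N$ is nonnegative, and it is at least $\varrho(\gamma_i)-o(1)$ on bounded sets. As $\int(1+u^2)^{-1}\dd u=\pi$, its difference from $\varrho(\gamma_i)$ tends to $0$ in $L^1$ on bounded sets. This is \eqref{reg}.
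\end{proof}

\begin{proof}[Proof of Theorem \ref{most}]
For $d>L^2$ take $\mathcal E=\emptyset$. In regime (V) let $g:=|\Sigma_0'/N-\varrho|$. By Lemma \ref{prop}(iii) and the semicircle law, $\varepsilon:=d^{-1}+\int_Ig\to0$. Set $\ell:=\varepsilon^{-1/4}(Nd)^{-1/2}$ and partition $I$ into intervals with lengths in $[\ell,2\ell]$. Call an interval exceptional if the integral of $g$ over it and its neighbours exceeds $\varepsilon^{1/2}\ell$. There are at most $3\varepsilon^{1/2}/\ell$ exceptional intervals. They contain $O(N\varepsilon^{1/2}+1/\ell)=o(N)$ of the points $\hg_i$, and we let $\mathcal E$ be the set of these indices. Every other index with $|\gamma_i|\ge\tau$ is regular, because $\ell_i=o(\ell)$ and $\varepsilon^{1/2}\ell=o(\ell_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Here we use the unshifted matrix $\cA/q$. Let $k:=\lfloor E^2d\rfloor$ and $x_N:=\operatorname{sgn}(E)\sqrt k/q$, so that $x_N\to E$. Each component that is a star with $k$ leaves and no loops contributes an eigenvalue $x_N$. The expected number of these components is at least
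\[
\frac N2\binom{N-1}kp^k(1-p)^{(k+1)N}.
\]
This is at least $Ne^{-E^2d^2-O(d)}$ if $E\neq0$, and at least $Ne^{-d-O(1)}$ if $E=0$. In either case $\E\Sigma(x_N)-\E\Sigma(x_N-)\ge N^{1/2+c}$. Both counts have variance $O(N)$, by vertex exposure and interlacing. Let $i$ be an integer nearest to the midpoint of their expectations. Then $\Sigma(x_N-)<i\le\Sigma(x_N)$ with probability $1-o(1)$, and $\gamma_i\to E$ by the semicircle law.
\end{proof}

\section{Proof of Proposition \ref{clt}}\label{s4}

We work in regime (S). Fix $\varepsilon\in(0,1]$ and put
\[
\eta_*:=\varepsilon L/N,\qquad\eta_1:=L^{-1/2},\qquad\rho:=|E|+\chi .
\]
Constants may depend on $\varepsilon$ unless we say otherwise. We compute the law of $F$ at $\eta_1$ and follow it down to $\eta_*$.

\subsection{First estimates}
Let $\eta_*\le\eta\le1$. Let $\Omega$ be the event that all $|G_{ij}|$ and all $|G^{(i)}_{jj}|$ are at most $\Gamma/2$ and that $\av_{ij}\cA_{ij}\le2p$. By \eqref{schur}, $G_{ij}^2=G_{ii}(G_{jj}-G_{jj}^{(i)})$. So Proposition \ref{ll}(i) and the Chernoff bound give a constant $\Gamma\ge2$ with $\P(\Omega^c)\le N^{-20}$. On $\Omega$, the entries of every $G'$ are at most $\Gamma$ in modulus, and $\av_{ij}|G_{ij}|^2\lesssim\chi^2$.

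\begin{lemma}\label{parity}
We have $\|\re G_{11}\|_2\lesssim\rho$ for $\eta_*\le\eta\le1$, and $\|\re G_{11}(\ii\eta)\|_2\lesssim\eta^{-2}N^{-1/2}$ for $\eta\ge1$. Moreover,
\begin{equation}\label{init}
\|\langle F(E+\ii\eta_1)\rangle+E\varrho(E)Z\|_2=o(\sigma(E)).
\end{equation}
\end{lemma}

\begin{proof}
Let $r:=\|\re G_{11}\|_2$. Define $\zeta_i$ by $\re(1/G_{ii})=-(E+\re\ul G+\zeta_i)$. On $\Omega$, \eqref{minor} gives $\av_j|G_{jj}-G^{(i)}_{jj}|^2\lesssim\chi^2$. Hence \eqref{schur}, \eqref{minor} and \eqref{quad} with $B=\re G^{(i)}$ yield $\|\zeta_i\|_2\lesssim\chi+r/q$. Now $\re G_{ii}=-|G_{ii}|^2(E+\re\ul G+\zeta_i)$. Averaging over $i$ and solving for $E+\re\ul G$, we obtain
\begin{equation}\label{re}
\re G_{ii}=-|G_{ii}|^2\Big(\frac{E-\av_j|G_{jj}|^2\zeta_j}{1+\av_j|G_{jj}|^2}+\zeta_i\Big).
\end{equation}
Thus $r\lesssim|E|+\chi+r/q$, which is the first claim. For $\eta\ge1$ and $E=0$, use $\|G\|\le1/\eta$ instead of $\Omega$. The same argument gives $r\lesssim\eta^{-2}(N^{-1/2}+r/q)$.

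At $\eta=\eta_1$ we have $|G_{ii}|\to1$ and $\im G_{ii}-\pi\varrho(E)\to0$ in probability, and these variables are bounded on $\Omega$. So \eqref{re} gives
\[
\|\im(G_{11}G_{22})+\pi E\varrho(E)\|_2\le o(1)|E|+C\chi .
\]
By Lemma \ref{es}, the square of the left side of \eqref{init} is at most $C\sqrt L+o(1)E^2/p$.
\end{proof}

\subsection{Loop equations}
From now on $\eta_*\le\eta\le\eta_1$. By \eqref{L2} and Cauchy's estimate,
\begin{equation}\label{G2}
\|\ul{G^2}\|_2\lesssim1+(\chi+q^{-1})/\eta .
\end{equation}
To display the symmetry at $E=0$, we rotate our variables:
\[
w:=-\ii z,\qquad\mu:=-\ii m,\qquad a_i:=-\ii G_{ii}\ind(|G_{ii}|\le\Gamma).
\]
Then $w+\mu=1/\mu$, and $|\im w|+\|\im a_1\|_2\lesssim\rho$ by Lemma \ref{parity}. Let
\[
M_k:=\av_ia_i^k,\qquad m_k:=\E M_k,\qquad c_{kl}:=\binom{-k}{l}q^{-2l},\qquad n:=\lceil10L\rceil,\qquad R:=4\Gamma .
\]
Note that $|c_{kl}|\le(k/q^2)^l$ and $n/q^2\to0$. We equip $\mathbb C^n$ with the norm $\|y\|:=\max_kR^{-k}|y_k|$. With $y_0:=0$, define for $1\le k\le n$
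\[
(\cL y)_k:=wy_k-y_{k-1}+\sum_{l=0}^{n-k}c_{kl}(m_{k+l}y_{l+1}+m_{l+1}y_{k+l}),\qquad
\cQ_k:=\sum_{l=0}^{n-k}c_{kl}\langle M_{k+l}\rangle\langle M_{l+1}\rangle .
\]

\begin{lemma}\label{linear}
We have $\|\cL^{-1}\|\lesssim1$. The first row $(v_k)$ of $\cL^{-1}$ satisfies
\[
v_1=\frac1{2\pi\varrho(E)}+o(1),\qquad\sum_{k\ge2}R^k|v_k|\lesssim q^{-2},\qquad\sum_{k\ge1}R^k|\im v_k|\lesssim\rho .
\]
\end{lemma}

\begin{proof}
Let $(\cL_0y)_k:=y_k/\mu+\mu^ky_1-y_{k-1}$. If $\cL_0y=b$, then $y_1=b_1/(w+2\mu)$ and $|y_k|\le|y_{k-1}|+|y_1|+|b_k|$. Hence $\|\cL_0^{-1}\|\lesssim1$. We have $|m_k-\mu^k|\le k\Gamma^{k-1}\E|a_1-\mu|$, and the terms with $l\ge1$ in $\cL$ have norm $O(n/q^2)$. So $\|\cL-\cL_0\|\to0$ and $\|\cL^{-1}\|\lesssim1$.

The first two claims on $v$ follow from $(\cL y)_1=(w+2m_1)y_1+O(q^{-2}\|y\|)$. Finally, $|\im m_k|\lesssim k\Gamma^{k-1}\rho$, so the entrywise imaginary part of $\cL$ has norm $O(\rho)$. So does $\im(\cL^{-1})=-\cL^{-1}(\im\cL)\overline{\cL}{}^{\,-1}$.
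\end{proof}

For given $i,j$ we write $\Psi_k:=a_i^{k-1}G_{ij}$.

\begin{lemma}\label{loop}
There are random variables $\cR_k$ with $|\cR_k|\lesssim(2\Gamma)^k\chi^2$ and $\|\cR_1\|_2\lesssim\chi^2(\chi+q^{-1}+\sqrt\eta)$ such that the following holds. Let $\phi$ be a function of the graph with $\E\phi=0$ and $|\phi|\lesssim N$. Put
\[
y_k:=\E M_k\phi,\qquad S_k:=\E\ind_\Omega\av_{ij}\Psi_k'\,\partial_{ij}\phi .
\]
Then $\|\cL y+S+\E(\cR+\cQ)\phi\|\lesssim N^{-10}$. Furthermore, on $\Omega$ and for $i\neq j$,
\begin{equation}\label{Psi}
\Psi_k'=a_i^{k-1}G_{ij}+\theta\frac{a_i^ka_j}{(1+a_ia_j/q^2)^k}+O\big((2\Gamma)^k|G_{ij}|/q\big).
\end{equation}
\end{lemma}

\begin{proof}
On $\Omega$, the identity $1+zG_{ii}=\sum_jH_{ij}G_{ij}$ gives $M_{k-1}-wM_k=N^{-1}\sum_{i,j}H_{ij}\Psi_k$. The contribution of $\Omega^c$ to any expectation below is $O(\Gamma^kN^{-10})$. So by \eqref{ibp},
\begin{equation}\label{loop1}
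\E(M_{k-1}-wM_k)\phi=\E\ind_\Omega\,\phi\av_{ij}\partial_{ij}\Psi_k+S_k+O(\Gamma^kN^{-10}).
\end{equation}
Let $i\ne j$ and abbreviate $(a,b,x):=(a_i,a_j,G_{ij})$. By \eqref{flip}, on $\Omega$,
\[
\partial_{ij}\Psi_k=\frac1\theta\bigg(\frac{a^{k-1}(x+\theta x^2+\theta ab)}{((1+\theta x)^2+\theta^2ab)^k}-a^{k-1}x\bigg).
\]
The right side is analytic and $O((2\Gamma)^k)$ on a polydisc $|a|,|b|,|x|\le3\Gamma/2$, $|\theta|\le\theta_0(\Gamma)$. It is invariant under $(x,\theta)\mapsto(-x,-\theta)$, and it equals $a^kb+(1-2k)a^{k-1}x^2$ at $\theta=0$. Expanding in $x$ and using Cauchy's estimates, we find
\begin{equation}\label{expand}
\partial_{ij}\Psi_k=\frac{a^kb}{(1+ab/q^2)^k}+\theta x\,g_k(a,b)+(1-2k)a^{k-1}x^2+O\big((2\Gamma)^k|x|^2/q\big).
\end{equation}
Here $g_k(a,b)=\sum_{r,s}g_{krs}a^rb^s$ has deterministic coefficients with $\sum_{r,s}|g_{krs}|\Gamma^{r+s}\lesssim(2\Gamma)^k$. This proves \eqref{Psi}.

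Now average \eqref{expand} over $i,j$. The terms $i=j$ cause an error $O((2\Gamma)^k/N)$. The first term gives $\sum_{l=0}^{n-k}c_{kl}M_{k+l}M_{l+1}$, up to a truncation error $O(R^k4^{-n})=O(R^kN^{-13})$. In the second term write $\theta=1/q-2\cA_{ij}/q$, and use
\[
|\av_{ij}a_i^rG_{ij}a_j^s|\le\Gamma^{r+s}\frac{\|G\|}N\le\Gamma^{r+s}\chi^2,\qquad \frac1q\av_{ij}\cA_{ij}|G_{ij}|\lesssim\frac{\sqrt p\,\chi}q\lesssim\chi^2\sqrt\eta .
\]
The third term gives $O((2\Gamma)^k\chi^2)$. For $k=1$ it gives $-\ul{G^2}/N$, which we bound by \eqref{G2}. Let $\cR_k$ be $\ind_\Omega$ times the sum of all these contributions other than the series and its truncation error. The claim follows from \eqref{loop1} and
\[
\E M_kM_l\phi=m_ky_l+m_ly_k+\E\langle M_k\rangle\langle M_l\rangle\phi .\qedhere
\]
\end{proof}

\begin{lemma}\label{four}
Let $\xi:=\chi(\chi+q^{-1})$. Then $\Lambda:=\max_{k\le n}R^{-k}\|\langle M_k\rangle\|_4\lesssim\xi$.
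\end{lemma}

\begin{proof}
Let the maximum be attained at $k_0$, and put $X:=R^{-k_0}\langle M_{k_0}\rangle$. We apply Lemma \ref{loop} with $\phi=\langle\overline X|X|^2\rangle$, for which $\Lambda^4=R^{-k_0}y_{k_0}\le\|y\|$.

We first bound $S$. On $\Omega$ and for $i\ne j$, the resolvent expansion gives
\[
G'_{ll}-G_{ll}=-2\theta G_{li}G_{lj}+O\big(q^{-2}(|G_{li}|^2+|G_{lj}|^2)\big).
\]
With $B:=\operatorname{diag}(a_l^{k-1})$, the Ward identity then yields
\[
\partial_{ij}M_k=\frac{2\ii k}N(GBG)_{ij}+O\big((2\Gamma)^k\chi^2/q\big).
\]
In the same way $|\partial_{ij}M_k|\lesssim(2\Gamma)^k\chi^2$ for all $i,j$, including $i=j$. The Hilbert--Schmidt norm satisfies $\|GBG\|_{\rm HS}\le\|B\|\,\|G\|_{\rm HS}/\eta$. Therefore
\[
(\av_{ij}|\partial_{ij}X|^2)^{1/2}\lesssim\chi\xi,\qquad|X'-X|\lesssim\xi,\qquad(\av_{ij}|\Psi_k'|^2)^{1/2}\lesssim(2\Gamma)^k(\chi+q^{-1}),
\]
the last by \eqref{Psi}. As $|\partial_{ij}\phi|\lesssim|\partial_{ij}X|(|X|+\xi)^2$, we conclude that $\|S\|\lesssim\xi^2(\Lambda^2+\xi^2)$.

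Next we bound $\cQ$. We have $|M_1-\mu|\lesssim\cD$. For any fixed $t>0$, Proposition \ref{ll}(i) and $d/L\to\infty$ thus give $\P(|\langle M_1\rangle|>t)\le\chi^8$. Using this for $l=0$ and $|M_{l+1}|\le\Gamma^{l+1}$ for $l\ge1$, we get
\[
R^{-k}\|\cQ_k\|_4\le(t+o(1))\Lambda+C\chi^2 .
\]
Since $\|\phi\|_{4/3}\le2\Lambda^3$, Lemmas \ref{linear} and \ref{loop} give
\[
\Lambda^4\lesssim\xi^2(\Lambda^2+\xi^2)+(t+o(1))\Lambda^4+\chi^2\Lambda^3,
\]
with a constant independent of $t$. Choosing $t$ small finishes the proof.
\end{proof}

Lemma \ref{four} implies $\|\cQ_k\|_2\lesssim R^k\xi^2$. Combining this with Lemmas \ref{linear} and \ref{loop}, we obtain for every $\phi$ as in Lemma \ref{loop}
\begin{equation}\label{resp}
\E M_1\phi=-\sum_kv_kS_k+O\Big(\chi^2(\chi+q^{-1}+\sqrt\eta)(1+\|\phi\|_2)\Big).
\end{equation}

\subsection{The flow in $\eta$}
Let $E_\alpha,s_\alpha$ be as in Proposition \ref{clt}, and set
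\[
z_\alpha:=E_\alpha+\ii\eta,\qquad Y(\eta):=\sum_\alpha s_\alpha\langle F(z_\alpha)\rangle,\qquad W(\eta):=\frac4{\pi^2}\sum_{\alpha,\beta}\frac{s_\alpha s_\beta\,\eta}{(E_\alpha-E_\beta)^2+4\eta^2}.
\]

\begin{lemma}\label{flow}
There is a function $e\ge0$ with $\int_{\eta_*}^{\eta_1}e=o(1)$ such that, for $\varphi(x)=x^2$, $\cos x$ or $\sin x$,
\[
\partial_\eta\E\varphi(Y)=-\tfrac12W\,\E\varphi''(Y)+O\big(e(\eta)(1+\|\dot\varphi(Y)\|_2)\big),
\]
where $\dot\varphi$ and $\varphi''$ are the first and second derivatives of $\varphi$.
\end{lemma}

\begin{proof}
Let $\phi:=\langle\dot\varphi(Y)\rangle$, which is real. We may take $\Omega$ to be the intersection of the events for $z_1,\dots,z_k$. On it $\partial_\eta F=-\frac N\pi\im M_1$, so
\begin{equation}\label{der}
\partial_\eta\E\varphi(Y)=-\frac N\pi\sum_\alpha s_\alpha\im\E M_1(z_\alpha)\phi+O(N^{-10}).
\end{equation}
We evaluate this by \eqref{resp}. Put $t_{ij}:=|G_{ij}|+|\re G_{ii}|+|\re G_{jj}|$. By Lemma \ref{parity}, $\E\ind_\Omega\av_{ij}t_{ij}^2\lesssim\rho^2$. On $\Omega$ and for $i\neq j$, \eqref{dF} and Taylor's formula give
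\[
\partial_{ij}\phi=-\frac2\pi\varphi''(Y)\sum_\beta s_\beta\im G_{ij}(z_\beta)+O\Big(\sum_\beta|s_\beta|\frac{t_{ij}(z_\beta)}q\Big).
\]
The fraction in \eqref{Psi} is real for real $a_i,a_j$, so its imaginary part is $O((2\Gamma)^kt_{ij})$. Hence Lemma \ref{linear} gives, at $z=z_\alpha$,
\[
\im\sum_lv_l\Psi_l'=\im(v_1G_{ij})+O\big((t_{ij}+\rho)/q\big).
\]
We multiply these two formulas and average over $i,j$. The terms $i=j$ contribute $O(\sum_\beta|s_\beta|/N)$, and $1/N=o(\chi^2)$.

For the main term we use
\[
\av_{ij}G_{ij}(z_\alpha)\im G_{ij}(z_\beta)=\frac{\ul{G(z_\alpha)G(z_\beta)}-\ul{G(z_\alpha)G(\bar z_\beta)}}{2\ii N}=-\frac{\pi\varrho(E_\alpha)}{N(z_\alpha-\bar z_\beta)}+o(\chi^2)\quad\text{in }L^2 .
\]
Indeed, the first trace is an average of $\ul{G^2}$ over the segment $[z_\alpha,z_\beta]$, so \eqref{G2} applies. The second trace equals $(\ul G(z_\alpha)-\ul G(\bar z_\beta))/(z_\alpha-\bar z_\beta)$, so \eqref{L2} applies. As $v_1=1/(2\pi\varrho(E_\alpha))+o(1)$, the Cauchy--Schwarz inequality for the error terms gives
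\[
-\im\sum_lv_lS_l=\frac2{\pi N}\sum_\beta\frac{s_\beta\,\eta\;\E\varphi''(Y)}{(E_\alpha-E_\beta)^2+4\eta^2}+O\Big(\sum_\beta|s_\beta|\,e_{\alpha\beta}\Big),
\]
where $e_{\alpha\beta}:=o(\chi^2)+\chi(|E_\alpha|+|E_\beta|)/q+|E_\alpha E_\beta|/q^2$. By \eqref{resp} and \eqref{der}, the claimed formula holds with
\[
e:=N\sum_\alpha|s_\alpha|\chi^2(\chi+q^{-1}+\sqrt\eta)+N\sum_{\alpha,\beta}|s_\alpha s_\beta|\,e_{\alpha\beta}+N^{-10}.
\]
Finally, $|s_\alpha|\lesssim L^{-1/2}$ and $|s_\alpha E_\alpha|\lesssim q/\sqrt N$, so that
\[
\int_{\eta_*}^{\eta_1}e\lesssim L^{-1/2}(1+L/q)+o(1)+\sqrt{\eta_1/L}+\eta_1=o(1).\qedhere
\]
\end{proof}

\subsection{Conclusion}
We have $\int_{\eta_*}^{\eta_1}|W|\lesssim1$ and
\[
\int_{\eta_*}^{\eta_1}W=\frac1{\pi^2}\sum_{\alpha,\beta}s_\alpha s_\beta\log\frac1{|E_\alpha-E_\beta|+N^{-1}}+o(1).
\]
By \eqref{init}, $Y(\eta_1)=-Z\sum_\alpha s_\alpha E_\alpha\varrho(E_\alpha)+o(1)$ in $L^2$. Lemma \ref{flow} with $\varphi(x)=x^2$ and Gronwall's inequality give $\E Y(\eta_*)^2\lesssim1$. With $\varphi=\cos$ and $\sin$, it gives
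\[
\E e^{\ii Y(\eta_*)}=\E e^{\ii Y(\eta_1)}\exp\Big(-\frac12\int_{\eta_*}^{\eta_1}W\Big)+o(1).
\]
This proves \eqref{gauss} with $F(E+\ii\eta_*)$ in place of $\tS(E)$. By \eqref{L2},
\[
\|\langle\tS(E)-F(E+\ii\eta_*)\rangle\|_2\le CN\int_0^{\eta_*}(\chi+q^{-1})\dd\eta\le C(\sqrt\varepsilon+o(1))\sqrt L ,
\]
where $C$ does not depend on $\varepsilon$. Taking $\varepsilon=1$ gives the first part of \eqref{gauss}. Letting $N\to\infty$ and then $\varepsilon\to0$ gives the second.

Lastly, $F(\ii\eta)\to N/2$ as $\eta\to\infty$. We integrate $\partial_\eta\E F(\ii\eta)=\frac N\pi\E\re G_{11}(\ii\eta)$, using Lemma \ref{parity} for $\eta\ge\eta_*$, and \eqref{L2} with $\re m(\ii\eta)=0$ for $\eta<\eta_*$. This gives $\E\tS(0)=N/2+O(\sqrt N)$. \qed

\section{Proof of Proposition \ref{weg}}\label{s5}

Let $\sG:=(A-z)^{-1}$. By the rank-one version of \eqref{minor}, it suffices to prove the claim for $\sG$, and Proposition \ref{ll}(ii) holds for $\sG$ after adjusting the constants. Let $\Omega$ be the event that its conclusion holds for $\sG$ and that all degrees are at most $L^3$. Then $\P(\Omega^c)\le N^{-1}=o(\eta)$.

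The vertices with $|\sG_{xx}|\le K$ contribute $\pi\varrho(E)+o(1)$ to $\E\im\ul\sG$. So we have to prove
\begin{equation}\label{goal}
\E\ind_\Omega\sum_x\im\sG_{xx}\ind(|\sG_{xx}|>K)=o(N).
\end{equation}
Set
\[
k:=\Big\lceil\frac{(1+\tau/2)L}{2d}\Big\rceil,\qquad\cB:=\{x:|\sG_{xx}|>d^2\}.
\]
The assumptions imply $d\gtrsim\sqrt L$. Hence $k\lesssim\sqrt L$, $(ed)^k=N^{o(1)}$ and $L^{12}\delta_N\to0$. Let $\mathcal X$ be the union of those components of the graph induced on $\cB$ that have at least $k$ vertices or contain a cycle. A loop counts as a cycle.

\subsection{Vertices outside $\mathcal X$}
Let $x\in\cB\setminus\mathcal X$, with component $T$. This is a tree with fewer than $k$ vertices, so its spectral radius is at most $\sqrt{k-1}$. The assumption on $E$ gives $\sqrt{k-1}/q\le(1-c)|E|$. Thus the restriction $A_T$ of $A$ to $T$ satisfies $\|(A_T-z)^{-1}\|\lesssim1$.

Let $e_y$ be the standard basis vectors and $u_y:=\sqrt\eta\,\sG e_y$, so that $\|u_y\|^2=\im\sG_{yy}$. For $t\in T$, the identity $\sG(A-z)e_t=e_t$ reads
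\[
\sum_{t'\in T}(A_T-z)_{t't}\,u_{t'}=\sqrt\eta\,e_t-\frac1q\sum_{y\notin T,\ y\sim t}u_y .
\]
The vertices $y$ on the right are not in $\cB$, so $\|u_y\|\le d$. On $\Omega$ we get $\|u_x\|\lesssim\sqrt k(1+L^3d)$, and hence $\im\sG_{xx}\le L^{12}$. The same bound is trivial for $x\notin\cB$. Therefore the vertices outside $\mathcal X$ contribute $O(NL^{12}\delta_N)=o(N)$ to \eqref{goal}.

\subsection{The size of $\mathcal X$}
Since $\im\sG_{xx}\le1/\eta=N^{1/2+o(1)}$, it remains to show that $\E\ind_\Omega|\mathcal X|\le N^{1/2-c}$.

The expected number of connected subgraphs with $j$ vertices and $j$ edges is at most $\binom Njj^jp^j\le(ed)^j$. So the components with fewer than $k$ vertices contribute $N^{o(1)}$. Every other vertex of $\mathcal X$ lies in a $k$-vertex subtree contained in $\cB$. The expected number of $k$-vertex subtrees of the graph is at most $N(ed)^k=N^{1+o(1)}$. Thus the following lemma completes the proof.

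\begin{lemma}
Let $T$ be a set of $k$ vertices. Conditionally on all edges inside $T$ and inside $T^c$, the event $\Omega\cap\{T\subset\cB\}$ has probability $O(N^{-1/2-\tau/5})$.
\end{lemma}

\begin{proof}
The real matrix $W:=\im\sG^{(T)}$ is fixed by the conditioning and satisfies $0\le W\le1/\eta$. Let $w_y:=W^{1/2}e_y$ and $c_1:=\frac12\inf\im m$, where the infimum is over $E\in I$ and $0<\eta\le1$. Call $y\notin T$ \emph{good} if $c_1\le W_{yy}\le2$. By \eqref{minor} applied $k$ times, $\Omega$ implies that $(1-o(1))N$ vertices are good, so we may assume this.

Let $U$ be the set of vertices outside $T$ with a neighbour in $T$. Split it into good and other vertices, $U=U_g\cup U_b$. Each $y\notin T$ belongs to $U$ independently with probability $p_1=(1-o(1))kp$. On $\Omega$ we have $|U|\le u:=kL^3$. We discard two events:
\begin{itemize}
\item some $y\in U$ has two neighbours in $T$, which has probability at most $Nk^2p^2=N^{-1+o(1)}$;
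\item $|U_g|\le2$, which has probability at most $e^{-(1-o(1))kd}\le N^{-1/2-\tau/5}$.
\end{itemize}

Suppose that $T\subset\cB$. Let $y\in U$, and let $t$ be its unique neighbour in $T$. Let $B$ be the $T^c\times T$ block of $A$. The $T\times T$ block of $\sG$ is $(A_T-z-B^*\sG^{(T)}B)^{-1}$. Its column $v$ with index $t$ therefore satisfies
\[
\Big\|\sum_{y'\in U}(Bv)_{y'}w_{y'}\Big\|^2=(Bv)^*W(Bv)\le\im\sG_{tt}.
\]
Since $(Bv)_y=\sG_{tt}/q$, we conclude that
\begin{equation}\label{dist}
\operatorname{dist}\big(w_y,\operatorname{span}\{w_{y'}:y'\in U\setminus\{y\}\}\big)^2\le q^2/|\sG_{tt}|\le1/d\qquad\text{for all }y\in U .
\end{equation}

We show that \eqref{dist} is unlikely. Put $\beta:=c_1/(4u)$, and let $P_V$ be the orthogonal projection onto a subspace $V$. A \emph{$V$-coincidence} is either a good vertex $y$ with $\|P_Vw_y\|^2>\beta$, or a pair of distinct good vertices with $|W_{yy'}|>\beta$. Suppose that a nonempty set $S\subset U_g$ contains no $V$-coincidence. The Gram matrix of the vectors $(1-P_V)w_y$, $y\in S$, then has diagonal entries at least $c_1-\beta$ and off-diagonal entries at most $2\beta$ in modulus. Its smallest eigenvalue is at least $c_1/2$. So each $w_y$ with $y\in S$ has squared distance at least $c_1/2$ from the span of $V$ and the other $w_{y'}$, $y'\in S$.

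Consequently \eqref{dist} forces $U_g$ to contain a $V_1$-coincidence $S_1$, where $V_1:=\operatorname{span}\{w_y:y\in U_b\}$. It also forces the nonempty set $U_g\setminus S_1$ to contain a $V_2$-coincidence, where $V_2:=V_1+\operatorname{span}\{w_y:y\in S_1\}$.

Condition on $U_b$, with $|U_b|\le u$. We have $\sum_y\|P_Vw_y\|^2\le\dim V/\eta$, and $\sum_{y'}W_{yy'}^2\le2/\eta$ for good $y$. So for $\dim V\le u+2$,
\[
\sum_{S\text{ a $V$-coincidence}}p_1^{|S|}\le p_1\frac{u+2}{\beta\eta}+p_1^2\frac{2N}{\beta^2\eta}=N^{-1/2+o(1)}.
\]
A union bound over the two disjoint coincidences gives probability at most $N^{-1+o(1)}$.
\end{proof}

\section{Proof of the local law}\label{s6}

Let $h\in\mathbb R^N$ consist of independent copies of $H_{12}$, and let $h_0$ be a copy of $H_{11}$. We take $h$, $h_0$ and $H$ independent, and write $\E_h$, $\P_h$ for integration over $(h_0,h)$. By \eqref{schur},
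\[
g(G):=(h_0-z-h^*Gh)^{-1}
\]
is the diagonal Green function entry of a new vertex attached to the graph.

\subsection{Two lemmas}

\begin{lemma}\label{ball}
Fix $c_0\in(0,1]$. Let $W$ be a deterministic real symmetric matrix with $0\le W\le1/\eta$ and with at least $N/2$ diagonal entries $\ge c_0$. If $\omega$ is large enough, then $\P(h^*Wh\le c_0/80)\le2e^{-c_0\omega/80}$.
\end{lemma}

\begin{proof}
Let $\mathsf g$ be a standard Gaussian vector and $y:=\sqrt{2\omega}\,W^{1/2}\mathsf g$. Since $|\E e^{\ii th_1}|\le\exp(-\frac{q^2}N(1-\cos\frac tq))$, we have
\[
\E e^{-\omega h^*Wh}=\E e^{\ii y\cdot h}\le\E e^{-\psi},\qquad\psi:=\frac{q^2}N\sum_j\Big(1-\cos\frac{y_j}q\Big).
\]
As $\omega\le q^2$, we get $\E\psi=\frac{q^2}N\sum_j(1-e^{-\omega W_{jj}/q^2})\ge c_0\omega/4$. Moreover,
\[
|\nabla_{\mathsf g}\psi|^2\le\frac{2\omega q^2}{N^2\eta}\sum_j\sin^2\frac{y_j}q\le\frac{4\omega}{N\eta}\psi\le4\psi ,
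\]
so $\sqrt\psi$ is $1$-Lipschitz. The Gaussian Poincar\'e inequality gives $(\E\sqrt\psi)^2\ge c_0\omega/4-1\ge c_0\omega/5$. Gaussian concentration gives $\P(\sqrt\psi\le\frac12\E\sqrt\psi)\le e^{-(\E\sqrt\psi)^2/8}$. Hence $\E e^{-\psi}\le2e^{-c_0\omega/40}$, and Markov's inequality concludes the proof.
\end{proof}

Call $f:\mathbb C\to\mathbb C$ \emph{admissible} if it is $O(1)$-Lipschitz, bounded by $O(1)$, and constant outside a disc of radius $O(1)$. Then $x\mapsto f(1/x)$ is $O(1)$-Lipschitz too. Put $\nu(f):=\av_jf(G_{jj})$ and $\Phi_f(G):=\E_hf(g(G))$.

\begin{lemma}\label{conc}
For admissible $f$, $N^{-1}\le\eta\le1$ and $t>0$, we have $\P(|\nu(f)-\Phi_f(G)|>t)\le Ce^{-ct^2N\eta}$.
\end{lemma}

\begin{proof}
We may assume that $f$ is real. By \eqref{schur} and the Ward identity, for every graph and every $x$,
\[
|\Phi_f(G)-\Phi_f(G^{(x)})|\lesssim\E_h\frac{|(Gh)_x|^2}{|G_{xx}|}\le\chi^2 .
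\]
Therefore $X:=\av_x\big(f(G_{xx})-\Phi_f(G^{(x)})\big)$ equals $\nu(f)-\Phi_f(G)+O(\chi^2)$. Together with \eqref{minor}, this shows that resampling row and column $x$ of $H$ changes $X$ by $O(\chi^2)$.

We now argue as in \cite{Ch}. Mark the resampled quantities by a tilde. Note that $\Phi_f(G^{(x)})$ is the conditional expectation of $f(G_{xx})$ given the entries outside row and column $x$. By exchangeability, for real $s$,
\[
|\E Xe^{sX}|=\frac12\Big|\av_x\E\big(f(G_{xx})-f(\widetilde G_{xx})\big)\big(e^{sX}-e^{s\widetilde X}\big)\Big|\le C|s|\chi^2\,\E e^{sX}.
\]
Thus $\E e^{sX}\le e^{Cs^2\chi^2/2}$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{ll}}
Let $2c_0:=\min\{\frac1{100},\frac14\inf\im m\}$, $K_0:=80/c_0$ and $K:=K_0+1$. Let $\cH(z)$ be the event that $\im G_{jj}(z)\ge2c_0$ for at least $3N/4$ indices $j$. Let $\Xi(z)$ be the intersection of the events $\cH(E+\ii2^l\eta)$ over all $l\ge0$ with $2^l\eta\le1$.

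By \eqref{minor} and $N\eta\to\infty$, on $\cH(z)$ the matrices $\im G$, $\im G^{(1)}$ and $\im G^{(12)}$ satisfy the assumption of Lemma \ref{ball}. Since $|g(G)|\le1/(h^*(\im G)h)$, we obtain
\begin{equation}\label{tail}
\P_h(|g(G)|>K_0)\le2e^{-c\omega}\ \text{ on }\cH(z),\qquad\P\big(\cH(z),\,|G_{11}|\vee|G_{11}^{(2)}|>K_0\big)\le4e^{-c\omega}.
\end{equation}
Let $f_1$ be admissible with $f_1(x)=x$ for $|x|\le K$ and $|f_1(x)|\le|x|$ everywhere. Below, $\pi(z)$ denotes a bound of the form $Ce^{-c\omega}$ in regime (S), and $Ce^{-N^c}$ in regime (V).

\medskip\noindent\emph{Step 1.} We claim that on $\Xi(z)$, outside an event of probability $\pi(z)$, there is a set $\cB$ of vertices such that
\begin{equation}\label{B}
|\cB|\le\frac N{d^2},\qquad\frac1N\sum_{j\notin\cB}|G_{jj}|^2\lesssim1,\qquad s:=\frac1N\sum_{j\notin\cB}G_{jj}=\nu(f_1)+O(\omega^{-1}).
\end{equation}
In regime (S) take $\cB=\emptyset$. By \eqref{mono}, \eqref{tail} and $d/L\to\infty$,
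\[
\E\ind_{\Xi(z)}|G_{11}|^2\ind(|G_{11}|>K_0)\lesssim\sum_{l:\,2^l\eta\le1}4^le^{-c\min\{q^2,2^lN\eta\}}\lesssim e^{-c\omega/2}.
\]
By Markov's inequality, $\av_j|G_{jj}|^2\ind(|G_{jj}|>K_0)\le\omega^{-1}$ outside an event of probability $\pi(z)$. This gives \eqref{B}.

In regime (V) take $\cB=\{j:|G_{jj}|>K\}$. Apply Lemma \ref{conc} with $f(x)=(|x|-K_0)_+\wedge1$ and $t=N^{-1/7}$, and use \eqref{tail}. As $N\eta\ge N^{1/3}$, outside an event of probability $\pi(z)$ we have
\begin{equation}\label{frac}
|\cB|/N\le2e^{-c\omega}+N^{-1/7},
\end{equation}
and \eqref{B} follows.

\medskip\noindent\emph{Step 2.} Assume \eqref{B}. Write $h=h'+h''$, where $h''$ is the restriction of $h$ to $\cB$. By \eqref{quad} and the Ward identity, $\E_h|h'^*Gh'-s|^2\lesssim\omega^{-1}$. Also $\E h_0^2\le1/N$.

With $\P_h$-probability at least $1-p|\cB|\ge1-1/d$, the vector $h''$ equals $b:=-(p/q)\ind_\cB$. We have $\|b\|^2\le1/N$, so $|b^*Gb|\le\chi^2$ and $\E_h|h'^*Gb|^2\le\chi^4$. It follows that for admissible $f$,
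\begin{equation}\label{Phi}
\Phi_f(G)=f\Big(-\frac1{z+s}\Big)+O(\omega^{-1/2}).
\end{equation}
On $\cH(z)$ we have $\im s\ge c_0$, so $|z+s|^{-1}\le K$. Apply Lemma \ref{conc} and \eqref{Phi} with $f=f_1$. Outside an event of probability $Ce^{-ct^2N\eta}$ we get $s=-1/(z+s)+O(\omega^{-1/2}+t)$. By \eqref{stab}, $s=m+O(\omega^{-1/2}+t)$. Applying them again with $f(x)=|x-m|\wedge1$, we arrive at
\begin{equation}\label{step}
\P\big(\Xi(z),\ \cD>C(\omega^{-1/2}+t)\big)\le\pi(z)+Ce^{-ct^2N\eta}\qquad(0<t\le1).
\end{equation}

\medskip\noindent\emph{Step 3.} We now bound $\P(\Xi(z)^c)$. With probability $1-e^{-cN}$ we have $\av_{ij}\cA_{ij}\le2p$. Then $\ul{H^2}\le5$, and $(H^2)_{jj}\le20$ for at least $3N/4$ indices. Jensen's inequality gives $\im G_{jj}\ge\eta/(2(H^2)_{jj}+10)$ for $\eta\le1$. So $\cH(z)$ holds on this event for $1/2\le\eta\le1$.

Next, if $\cD(z)\le\frac18\inf\im m$, then \eqref{mono} implies $\cH(E+\ii\eta/2)$. Taking a small constant $t$ in \eqref{step}, we get
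\[
\P\big(\Xi(z)\setminus\Xi(E+\ii\eta/2)\big)\le\pi(z).
\]
Summing over the $O(L)$ dyadic scales gives $\P(\Xi(z)^c)\le\pi(z)$, after adjusting the constants. In regime (S) this uses $d/L\to\infty$.

In regime (S), the bound on $\cD$ now follows from \eqref{step}; it is trivial for $t\lesssim\omega^{-1/2}$. The bound on the entries follows from \eqref{mono} and from \eqref{tail} at $E+\ii u\eta$; it is trivial for $u\eta>1$. In regime (V), use \eqref{frac} and \eqref{step} with $t=N^{-1/7}$. \qed

\end{document}
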